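\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\dOrb}{\partial Orb}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\hor}{hor}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}
\newcommand{\bC}{\mathbb{C}}\newcommand{\bF}{\mathbb{F}}
\newcommand{\bV}{\mathbb{V}}\newcommand{\bX}{\mathbb{X}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
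\newcommand{\cI}{\mathcal{I}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bO}{\breve{\mathcal{O}}}
\newcommand{\oY}{\overline{\mathcal{Y}}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Lot}{\otimes^{\mathbb{L}}}

\begin{document}

\title[The AFL for Lie algebras and planar orders]{The Arithmetic Fundamental Lemma for Lie algebras and for planar orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The Arithmetic Fundamental Lemma (AFL) of W.~Zhang \cite{Z1} equates derivatives of orbital integrals with intersection numbers on unitary Rapoport--Zink spaces. Its group version is a theorem in odd residue characteristic, by work of W.~Zhang \cite{Z3}, Mihatsch--Zhang \cite{MZ} and Z.~Zhang \cite{ZZ}. These proofs pass through Shimura varieties. The Lie algebra version is known in fewer cases. Mihatsch \cite[Theorem 2.5]{M1} shows that it is equivalent to the group version if $q\geq n+2$ and the intersection is zero-dimensional, and he verifies it for $n=3$ by a local computation. For intersections of positive dimension, no Lie algebra identity is formulated in \cite{M1} or \cite{M2}.

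We prove the Lie algebra version for all $n$, all odd $q$ and all regular semi-simple elements (Theorem \ref{thmlie}). It is a special case of an AFL for orders with planar singularities (Theorem \ref{thmplanar}). Such an order need not be generated by one element, so no Cayley transform relates this statement to the group version. Our proof is local and does not use the group version, of which it gives a new proof. We also show that the statement fails for general Gorenstein orders.

Section 2 reduces the problem to planar orders and shows that the intersection number depends only on a certain finite ring. Section 3 determines how far a homomorphism lifts at a point with complex multiplication by an arbitrary order. Section 4 compares the two sides. The concluding argument with the Weil representation is adapted from Beuzart-Plessis \cite{BP}. The separation of horizontal and vertical cycles follows Li and Zhang \cite{LZ}, whose theorem on vertical cycles we use. The main new ingredient is the formula for horizontal cycles, Theorem \ref{thmcm}.

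\subsection{Statement of the AFL}
Let $F/F_0$ be an unramified quadratic extension of $p$-adic fields, $p\neq2$. Write $\cO=\cO_{F_0}$, with uniformizer $\pi$ and residue cardinality $q$. Let $\breve F\subset\bC_p$ be the completed maximal unramified extension, with ring of integers $\bO$ and residue field $\bF$. The valuation $v$ of $\bC_p$ satisfies $v(\pi)=1$, and $\eta(a)=(-1)^{v(a)}$ for $a\in F^\times$. For an $\cO$-module $M$, we write $\ell(M)$ for its length and put $M_F=\cO_F\otimes_\cO M$.

Let $\cN_n$ be the Rapoport--Zink space of principally polarized unitary $\cO_F$-modules of signature $(1,n-1)$, with framing object $\bX_n$, as in \cite[\S1.1]{M1}. It is formally smooth over $\bO$ of relative dimension $n-1$, with tangent bundle $\cT_{\cN_n}$. Let $\cL$ be the line in the universal Lie algebra on which $\cO_F$ acts through the structure map. Let $\oY/\bO$ be the canonical lift of signature $(0,1)$. The space
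$$\bV_n=\Hom^0_{\cO_F}(\oY_\bF,\bX_n),\qquad h(u,u')=u'^*u,$$
is hermitian of dimension $n$ and \emph{non-split}, meaning that it has no self-dual lattice. We have $\End^0_{\cO_F}(\bX_n)=\End_F(\bV_n)$. For a set $S$ of vectors or of endomorphisms, $\cZ(S)\subset\cN_n$ denotes the locus where all its elements lift to homomorphisms. If $u\neq0$, then $\cZ(u)$ is a Cartier divisor \cite{KR}. If $L$ is a lattice of full rank, then $\cZ(L)$ is a proper scheme on which $\pi$ is nilpotent \cite[\S2]{LZ}.

Let $Z$ be such a proper scheme inside a regular formal scheme $\cM$. Its normal cone is a scheme of finite type, so the Segre class $s(Z,\cM)$ is defined \cite[Chapter 4]{F}. Chow groups have rational coefficients, and $\deg$ is the degree of the zero-dimensional part.

The decomposition $\bX_n=\bX_{n-1}\times\oY_\bF$ gives $\bV_n=\bV_{n-1}\oplus Fe$ with $h(e,e)=1$, and $\cZ(e)=\cN_{n-1}$. We identify $\bV_{n-1}$ with $F^{n-1}$ and $e$ with the last basis vector of $F^n$. Let $\fu(F_0)$ be the Lie algebra of $U(\bV_n)$ and let $\fs(F_0)=\{y\in M_n(F)\mid \bar y=-y\}$. Regular semi-simplicity and matching refer to conjugation by $GL_{n-1}(F)$. For $y\in\fs(F_0)_{\mathrm{rs}}$, put
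$$O_y(s)=\int_{GL_{n-1}(F_0)}1_{\fs(\cO)}(g^{-1}yg)\,\eta(\det g)|\det g|^s\,dg,\qquad \omega(y)=\eta\big(\det(y^ie)_{0\leq i<n}\big),$$
where $GL_{n-1}(\cO)$ has volume $1$. Let $\partial O_y$ be the derivative at $s=0$.

For $x\in\fu(F_0)_{\mathrm{rs}}$, the intersection $\Delta\cap\Delta_x$ of \cite{M1} is the subscheme $\cZ(e)\cap\cZ(x)$ of $\Delta\cong\cN_{n-1}$. It is proper because $e$ is a cyclic vector for $x$. The normal bundle of $\Delta$ in $\cN_{n-1}\times\cN_n$ is the restriction of $\cT_{\cN_n}$, and we define
\begin{equation}\label{defint}
\Int(x)=\deg\big(c(\cT_{\cN_n})\cap s(\Delta\cap\Delta_x,\Delta)\big).
\end{equation}

\begin{thm}[AFL, Lie algebra version]\label{thmlie}
Let $n\geq2$ and let $y\in\fs(F_0)_{\mathrm{rs}}$ match $x\in\fu(F_0)$. Then
$$-\omega(y)\,\partial O_y=\log(q)\Int(x).$$
If $\Delta\cap\Delta_x$ is zero-dimensional, then $\Int(x)$ is its length. In particular, \cite[Conjecture 1.4]{M1} holds for all $n$ and all odd $q$.
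\end{thm}

We call a finite free commutative $\cO$-algebra $R$ \emph{planar} if its local rings have embedding dimension at most two. Then $R=A/(P)$, where $A$ is a finite product of two-dimensional complete regular local rings, flat over $\cO$ and with finite residue fields. Indeed, a local factor of $R$ is a quotient of some $\cO_1[[s,t]]/(\pi-f)$ with $\cO_1/\cO$ unramified and $f\in(s,t)$. The kernel is principal since $R$ is Cohen--Macaulay. In particular, $R$ is Gorenstein. We fix $A$ and a generator $\lambda$ of the $R$-module $\Hom_\cO(R,\cO)$.

Suppose that $R$ acts faithfully on $\bV_n$ by self-adjoint endomorphisms, and let $u\in\bV_n$ be such that $L=R_Fu$ has full rank. Define $Q=Q(u)\in R[1/p]^\times$ by $h(au,u)=\lambda(aQ)$ for $a\in R$. Then $L^\vee=Q^{-1}L$. The ring $R$ acts on $\cL|_{\cZ(R)}$ through a character, whose graph is a closed immersion
$$\cZ(R)\longrightarrow\cM:=\cN_n\times_{\Spf\cO}\Spf A.$$
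The formal scheme $\cM$ is regular of dimension $n+1$. The scheme $Z=\cZ(R)\cap\cZ(u)\subset\cZ(L)$ is proper, and we define
$$\Int(R,u)=\deg\big(c(\cT_{\cN_n})\,c(\cL)\cap s(Z,\cM)\big).$$
This has the shape of Siebert's formula for a virtual fundamental class \cite{Si}. The obstruction bundle behind it is constructed in Lemma \ref{lemobs}.

\begin{thm}[AFL for planar orders]\label{thmplanar}
For all $(R,u)$ as above,
\begin{equation}\label{eqmain}
\Int(R,u)=\sum_{QR\subset I\subset R}(-1)^{\ell(R/I)+1}\,\ell(R/I),
\end{equation}
where $I$ runs over ideals. In particular, $\Int(R,u)$ does not depend on $A$.
\end{thm}

For example, let $K_1,K_2\neq F_0$ be totally ramified extensions. Then $R=\cO_{K_1}\times_{\bF_q}\cO_{K_2}$ is planar, but $R_F$ is not generated by one element over $\cO_F$.

\begin{rmk}
No formula in terms of lengths can hold in general. Let $t$ be self-adjoint on $\bV_3$ with $t^3=0$, and let $j$ be a cyclic vector with $Q(j)=\pi^3$. For a unit $\delta$ of trace zero, consider $x=\left(\begin{smallmatrix}\delta t&j\\-j^*&0\end{smallmatrix}\right)$. By \S\ref{subsecan}, $\Int(x)$ is the sum \eqref{eqmain} for the ring $\cO[t]/(t^3,\pi^3)$ of length $9$. This ring has $1$, $1$, $q+1$, $q^2+q+1$, $q^2+q+1$ ideals of colength $0,\dots,4$, and the remaining numbers follow by duality. So $\Int(x)=(q+1)(5-2q)<0$.
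\end{rmk}

\section{Reduction to planar orders}
We first construct the obstruction bundle of $\cZ(R)$ and show that $\Int(R,u)$ depends only on $R/QR$. This invariance takes over the role of the Cayley transform in \cite{M1}. Then we deduce Theorem \ref{thmlie} from Theorem \ref{thmplanar}. We write $\cN=\cN_n$, $\bV=\bV_n$ and $\breve A=A\widehat\otimes_\cO\bO$.

\subsection{Deformations and Segre classes}
Let $\cD$ be the rank $n$ summand of the covariant relative Dieudonn\'e crystal on which $\cO_F$ acts through the structure map, and let $\cF=\ker(\cD\to\cL)$. By Grothendieck--Messing theory \cite{ACZ,M2}, deformations along a square-zero thickening correspond to lifts of $\cF$. A self-adjoint endomorphism deforms if and only if it preserves the lift. A homomorphism $u$ deforms if and only if the lift contains the image of the corresponding summand for $\oY$. Hence
\begin{equation}\label{eqtangent}
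\cT_\cN\cong\cF^\vee\otimes\cL,\qquad \cO_\cN(\cZ(u))|_{\cZ(u)}\cong\cL.
\end{equation}

\begin{lem}[Fulton]\label{lemfulton}
Let $Z$ be a proper scheme over $\mathcal S=\Spf\bO$ or $\Spf\breve A$, and let $Z\to\cM_1$ be a closed immersion into a formally smooth formal $\mathcal S$-scheme, locally formally of finite type. Then $c(\cT_{\cM_1/\mathcal S})\cap s(Z,\cM_1)$ does not depend on $\cM_1$.
\end{lem}
\begin{proof}
We follow \cite[Example 4.2.6]{F}. Passing to a product, we may assume that the two embeddings are related by a formally smooth map $\cM_1\to\cM_2$. After completion along $Z$, this map is locally a projection $\cM_2\times\widehat{\mathbb A}^k\to\cM_2$ with $Z$ in the zero section. So $0\to\cT_{\cM_1/\cM_2}\to C_Z\cM_1\to C_Z\cM_2\to0$ is an exact sequence of cones, and \cite[Example 4.1.6]{F} applies.
\end{proof}

\subsection{Planar orders on the geometric side}
Put $Y=\cZ(R)$ and let $\cI$ be its ideal in $\cM$.

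\begin{lem}\label{lemobs}
There are a vector bundle $\cV$ of rank $n$ on $Y$ and a surjection $\cV^\vee\to\cI/\cI^2$. On every reduced projective $\bF$-subscheme of $Y$, we have $c(\cV)=c(\cT_\cN)$.
\end{lem}
\begin{proof}
Let $S$ be an affine scheme of finite type over $\bO$ with a map to $\cM$. Put $A_S=\breve A\otimes_{\bO}\cO_S$ and $J_S=\ker(A_S\to\cO_S)$. The module $J_S$ is flat over $\cO_S$, and its formation commutes with base change. If $S$ maps to $Y$, then $\cD_S$ is an $A_S$-module. Resolving $J_S$ by finite free $A_S$-modules, we represent $J_S\Lot_{A_S}\cD_S$ by a complex of vector bundles on $S$, compatibly with base change.

Let $S=\Spec\bF$. Then $\cD_S=M_0/\pi M_0$, where $M_0$ is a summand of the Dieudonn\'e module. It is an $\breve A$-module which is finite free over $\bO$, so it has projective dimension at most one. The same then holds for $\cD_S$ over $A_S$. Hence $\mathrm{Tor}_i(J_S,\cD_S)=\mathrm{Tor}_{i+1}(\bF,\cD_S)=0$ for $i\geq1$. It follows for all $S\to Y$ that the complex is a vector bundle in degree zero. This defines a vector bundle $\cE=J\otimes\cD$ on $Y$.

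On the first infinitesimal neighborhood of $Y$ in $\cM$, the ring $R$ still acts on $\cD$ by the crystal property. Consider there the map $J\otimes\cD\to\cD\to\cL$. It vanishes exactly where $R$ preserves $\cF$ and acts on $\cL$ through the projection to $\Spf A$. This locus is $Y$. So the map induces a surjection $\cE\to\cL\otimes\cI/\cI^2$, and we put $\cV=\cE^\vee\otimes\cL$.

Finally let $S\subset Y$ be reduced, connected and projective over $\bF$. It lies over a single point $A_\bF\to\bF$, and $\cD_S\Lot_{A_\bF}\bF$ has class $[\cD]-[\cE]$ in $K_0(S)$. Choose a non-zero-divisor $a\in A_\bF$ vanishing exactly at that point. Then $A_\bF/(a)$ is a non-zero iterated extension of copies of $\bF$, and $\cD_S\Lot A_\bF/(a)$ has class $[\cD]-[\cD]=0$. So $[\cD]-[\cE]$ is torsion. Thus $\cV$ has rank $n$ and $c(\cV)=c(\cD^\vee\otimes\cL)=c(\cT_\cN)$.
\end{proof}

So $Z$ is locally cut out by $n+1$ equations in $\cM$. If it is zero-dimensional, it is a local complete intersection and $\Int(R,u)$ is its length.

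If $Q\notin R$, then $L\not\subset L^\vee$, so $Z$ is empty and both sides of \eqref{eqmain} vanish. Otherwise write $R/QR=A/\fa$. Then $L^\vee/L\cong(A/\fa)_F$, and $h$ induces on it a perfect hermitian form with values in $F/\cO_F$. Any two such forms for which $A$ is self-adjoint differ by a unit of $A/\fa$, and every unit is a norm from $(A/\fa)_F$. So \emph{the hermitian $A_F$-module $L^\vee/L$ depends only on $\fa$}.

\begin{prop}\label{propinv}
For fixed $A$, the number $\Int(R,u)$ depends only on $\fa$.
\end{prop}
\begin{proof}
Let $(R,u)$ and $(R',u')$ give the same ideal, with ranks $n\leq n'$. Put $L_1=L\oplus U$, where $U$ is self-dual of rank $n'-n$, and fix an $A_F$-linear isometry $L^\vee/L\cong L'^\vee/L'$.

We first lift it to an isometry $L_1\cong L'$. Choose any $\cO_F$-linear isomorphism $g:L_1^\vee\to L'^\vee$ which lifts it. Then $h'(ga,gb)=h((1+\beta)a,b)$, where $\beta$ is self-adjoint, $\beta L_1^\vee\subset L_1$, and $1+\beta$ is an automorphism of $L_1^\vee$. Split $\cO[\beta]$ into a factor where $\beta$ is topologically nilpotent and one where it is a unit. On the first let $k=(1+\beta)^{1/2}$, and on the second let $k$ be any element of norm $1+\beta$. Then $k\in1+\beta\cO_F[\beta]$ and $k^*k=1+\beta$, so $gk^{-1}$ is the required isometry.

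Identify $L_1$ with $L'$. The map $X\mapsto X\times(U\otimes\oY)$ identifies $\cN_n$ with $\cZ(U)\subset\cN_{n'}$, and hence $\cZ(L)$ with $\cZ(L')$, compatibly with $\cL$. An element $a\in A$ gives two endomorphisms of $\bV_{n'}$: its action through $R'$, and its action through $R$ extended by zero on $U$. Their difference maps $L'^\vee$ to $L'$. So it is a sum of terms $u_1u_2^*$ with $u_1,u_2\in L'$. Over $\cZ(L')$, each term is a homomorphism which factors through $\oY$, and which therefore acts by zero on $\cL$. Hence $Z=Z'$ as schemes over $\Spf\breve A$. Now apply Lemma \ref{lemfulton}.
\end{proof}

\subsection{Planar orders on the analytic side}\label{subsecan}
Let $\dOrb(Q)$ be the right hand side of \eqref{eqmain} and put
$$\Orb(Q)=\sum_{QR\subset I\subset R}(-1)^{\ell(R/I)}.$$
Taking annihilators in the Gorenstein ring $R/QR$ exchanges $\ell(R/I)$ and $\ell(I/QR)$. So $\Orb(Q)=0$ if $\ell(R/QR)$ is odd. This is the case when $Q$ comes from a non-split space.

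\begin{prop}\label{propred}
Theorem \ref{thmplanar} implies Theorem \ref{thmlie}.
\end{prop}
\begin{proof}
Both sides vanish unless the characteristic polynomial of $x$ is integral, so assume this. Let $R$ be the ring of self-adjoint elements of $\cO_F[x]$. Then $R_F=\cO_F[x]$, and we can take for $A$ a product of completions of $\cO[t]$. It is formally smooth over $\cO$ with trivial tangent bundle. By Lemma \ref{lemfulton} and \eqref{eqtangent},
$$\Int(R,e)=\deg\big(c(\cT_{\cN_{n-1}})\,c(\cL)\cap s(Z,\cN_{n-1})\big)=\Int(x).$$
This also proves the assertion about lengths.

As in \cite{Y}, the orbital integral counts lattices. Matching identifies $R$ with $\cO_F[y]\cap M_n(F_0)$ in such a way that $e^*(ae)=\lambda(aQ)$, where $e^*$ is the last coordinate. The map $g\mapsto N=g\cO^n$ identifies $GL_{n-1}(F_0)/GL_{n-1}(\cO)$ with the set of lattices such that $e\in N$ and $e^*(N)\subset\cO$. The matrix $g^{-1}yg$ is integral if and only if $N$ is $R$-stable. So the contributing lattices are the $N=Q^{-1}Ie$ with $QR\subset I\subset R$. Put $m=v(\det(y^ie)_i)$. Then $v(\det g)=m-\ell(I/QR)$ and $\omega(y)=(-1)^m$, whence
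$$\omega(y)O_y(s)=q^{-ms}\sum_I(-q^s)^{\ell(I/QR)}.$$
The sum vanishes at $s=0$. Differentiating gives $-\omega(y)\partial O_y=\log(q)\dOrb(Q)$.
\end{proof}

\begin{rmk}
The same proof applies to a regular semi-simple $g\in U(\bV_n)$, with the norm one torus in place of $\Spec\cO[t]$. In that case $\Delta_g$ is regular of middle dimension, and \eqref{defint} is the usual intersection product of $\Delta$ and $\Delta_g$ \cite[Proposition 6.1]{F}. So Theorem \ref{thmplanar} also contains the group version.
\end{rmk}

\section{Lifting homomorphisms to CM points}
Let $\cO'\subset\bC_p$ be the ring of integers of a finite extension of $\breve F$, and let $X\in\cN(\cO')$. For $u\in\bV$, let $\mu(u)\in[0,\infty]$ be the valuation at $X$ of a local equation of $\cZ(u)$. We compute $\mu$ when $X$ has complex multiplication. For $n=2$ this belongs to the theory of quasi-canonical lifts of Gross and Keating \cite{GK}, and the case of maximal orders is due to Howard \cite{H}. Q.~Li \cite{Li} has an integral formula in a similar spirit on Lubin--Tate spaces.

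Hermitian spaces carry the measure with $\vol(L)\vol(L^\vee)=1$.

\subsection{A one-dimensional group}
We recall some Dieudonn\'e theory, see \cite[\S\S2--4]{KR} and \cite[\S2]{LZ}. Let $M=M_0\oplus M_1$ be the Dieudonn\'e module of $X_\bF$, with Verschiebung $\mathbf V$ and with $M_0$ corresponding to $\cD$. Evaluation at a suitable generator $1_0$ of the corresponding summand for $\oY_\bF$ identifies $\bV$ with the fixed vectors of $\tau=\pi\mathbf V^{-2}$ in $M_0[1/p]$. The lattice $L=\{\mu>0\}$ equals $\bV\cap\mathbf VM_1$, and $\pi L^\vee\subset L\subsetneq L^\vee$. Dually, $L^\vee\otimes\bO$ is the smallest $\tau$-stable lattice containing $M_0$.

By \cite[Theorem 5.2.1]{SW} and its proof, $p$-divisible groups over $\cO_{\bC_p}$ are equivalent to pairs consisting of a Tate module $T$ and a subspace $\Lie\otimes\bC_p$ of $T\otimes\bC_p(-1)$. The generic fiber is the preimage of this subspace under the logarithm of $T(-1)\otimes\widehat{\mathbb G}_m$. Let $H$ correspond to $(T(X),\cL\otimes\bC_p)$. It has dimension one, and its generic fiber is $\log^{-1}(\cL\otimes\bC_p)$ inside that of $X$. The identity component of this generic fiber is an open unit disc. Let $v_H$ be the valuation of a coordinate on it, centered at the origin, and extend $v_H$ by zero to the other components.

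Fix a generator $\mathbf t=(t_k)_{k\geq0}$ of $T(\oY)$. The group $\widetilde X=\varprojlim_\pi X(\cO_{\bC_p})$ depends only on $X$ modulo $\pi$ up to isogeny. So every $u\in\bV$ gives an element $u(\mathbf t)\in\widetilde X$. We write $u(\mathbf t)_0$ for its image in $X(\cO_{\bC_p})$.

\begin{prop}\label{propdisc}
The point $u(\mathbf t)_0$ lies in $H$. Put $\tilde\mu(u)=v_H(u(\mathbf t)_0)$. There is a constant $c>0$ such that $\tilde\mu=\mu+c$ on $L^\vee$ and $\tilde\mu\leq c$ outside $L$.
\end{prop}
\begin{proof}
\emph{The group of extensions.} For $S$ over $\Spf\cO'$, let $\cG(S)$ be the set of extensions $0\to X_S\to X'\to\oY_S\to0$ of strict formal $\cO$-modules with $\cO_F$-action, equipped with an $\cO_F$-linear splitting $\sigma$ up to isogeny. This is an $\cO_F$-module under Baer sum, analogous to the formal Brauer group of a supersingular K3 surface. The splitting gives a framing of $X'$. Lifting a quasi-homomorphism is a closed condition \cite[Proposition 2.9]{RZ}, so is strictness, and exactness is an open condition. Hence $\cG$ is a locally closed formal subscheme of a Rapoport--Zink space over $\cO'$.

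Lifts along a square-zero ideal $\mathfrak b$ correspond to lifts of the Hodge filtration which are compatible with the extension. These form a torsor under $\Hom_{\cO_F}(\mathrm{Fil}\,\oY,\Lie X)\otimes\mathfrak b\cong\cL\otimes\mathfrak b$. So $\cG$ is formally smooth of relative dimension one, and $\cO_F$ acts on its Lie algebra through the structure map. For $u\in\bV$, let $[u]\in\cG(\cO')$ be the trivial extension with $\sigma=(u,1)$. It vanishes exactly where $u$ is a homomorphism.

If $\pi^k\sigma$ is a homomorphism, it restricts to a map $\oY[\pi^k]\to X$, and $X'$ is the pushout of $\oY$ along this map. So $\cG$ embeds into $\varinjlim_k\Hom_{\cO_F}(\oY[\pi^k],X)$.

\emph{The identity component.} Put $W=L^\vee/L$ and let $U\subset W_\bF=W\otimes_{\bF_{q^2}}\bF$ be the image of $M_0$. The group $G=\{y\in W_\bF\mid\tau y-y\in U\}$ is an \'etale cover of $U$ with kernel $W$. We claim that it is connected. Otherwise some non-zero $\bF_{q^2}$-linear form $\chi$ on $W$ kills $G^0\cap W$. Then $\chi|_{G^0}$ descends to a polynomial $f$ on $U$ with $f^{q^2}-f=\chi|_U$. Comparing degrees gives $\chi|_U=0$, against the minimality of $L^\vee\otimes\bO$.

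For a lift $y$ of a point of $G$, the module generated by $M$, $1_0-y$ and $\mathbf V^{-1}(1_0-y)$ is the Dieudonn\'e module of an extension as above. The same formula defines a display over the perfection of $G$. By \cite{ACZ} we obtain a morphism $G^{\mathrm{perf}}\to\cG$, which sends $u\in W$ to the reduction of $[u]$. So the identity component $\cG^0$ contains $[L^\vee]$, and its reduced subscheme is not a point. As $\cG^0_\bF$ is formally smooth of dimension one, it is therefore a smooth connected algebraic group of dimension one. It is killed by a power of $p$, so it is $\mathbb G_a$. Hence $\cG^0=\Spf\cO'\langle z\rangle$ with zero section $z=0$, and
\begin{equation}\label{eqz}
\mu(u)=v(z([u]))\qquad(u\in L^\vee).
\end{equation}

\emph{Comparison with $H$.} Evaluating a map $\oY[\pi^k]\to X$ at $t_k$ defines an $\cO_F$-linear morphism $\ev:\cG\to X$ over $\cO_{\bC_p}$, with $\ev[u]=u(\mathbf t)_0$. It is injective on the torsion of $\cG(\cO_{\bC_p})$, since a map of finite flat group schemes is determined by its generic fiber.

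We claim that
\begin{equation}\label{eqnonzero}
u\mapsto\ev[u]\ \text{ does not vanish on any lattice of }\bV.
\end{equation}
If $\ev[u]=0$, then $u$ induces a Galois equivariant map $T(\oY)\to T(X)$. By Tate's theorem, this map comes from a homomorphism $u'$ over $\cO'$. Non-zero elements of $\bV$ have left inverses and cannot kill $\mathbf t$, so $u=u'$. If this happened on a lattice, $X$ would be isogenous to $\oY^n$, which has a different signature.

The generic fiber of $\cG^0$ is a closed unit disc. The derivative of $\log\circ\ev$ on it takes values in $\cL\otimes\bC_p$ by $\cO_F$-linearity. So $\ev$ maps the disc to the identity component of $H$. Every $[u]$ has a multiple in $\cG^0$, and the first assertion follows. By \eqref{eqnonzero}, the kernel of $\ev$ on the disc is finite. So an element of $\ker(\ev)$ with a multiple in $\cG^0$ is torsion, hence zero.

Thus $\ev$ is injective on the disc. By Weierstrass preparation, it is an isomorphism onto a disc $\{v_H\geq c\}$ with $c>0$, and it raises valuations by $c$. With \eqref{eqz} we get $\tilde\mu=\mu+c$ on $L^\vee$. If $\tilde\mu(u)>c$, then $\ev[u]=\ev(g)$ for some $g\in\cG^0$ with $v(z(g))>0$. Then $[u]=g$, so $u\in L$.
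\end{proof}

We use the proposition in the following form. Suppose that $\tilde\mu=\sum_{j\in\mathbb Z}c_j1_{L_j}$ for a decreasing chain of lattices and $c_j>0$. Then $\{\tilde\mu>c\}=L$ and $\{\tilde\mu\geq c\}\supset L^\vee$ are consecutive members of the chain. Since $\vol(L)<1<\vol(L^\vee)$,
\begin{equation}\label{eqtrunc}
\mu=\sum_{\vol(L_j)<1}c_j1_{L_j}.
\end{equation}

\subsection{Points with complex multiplication}
Let $K/F_0$ be a finite extension with uniformizer $\varpi$, ramification index $e_K$ and inertia degree $f_K$. Put $r=q^{f_K}$. A \emph{hermitian $K$-line} is a free $K_F$-module of rank one with a non-degenerate $F$-valued hermitian form for which $K$ is self-adjoint. We call $K$ \emph{inert} if $f_K$ is odd, so that $K_F$ is a field, and \emph{split} otherwise.

Let $K$ be inert. There are two hermitian $K$-lines $V^+$ and $V^-$, of which $V^-$ is non-split. For $j\in\mathbb Z$, let $\Gamma_j$ be the $\cO_{K_F}$-lattice in the line of sign $(-1)^j$ such that $\Gamma_j^\vee=\varpi^{-j}\Gamma_j=\Gamma_{-j}$. It has volume $r^{-j}$. Put $\Xi_j=\Gamma_j\oplus\Gamma_{j+1}\subset V^+\oplus V^-$. For a function $\varphi$ on one of the lines, we define a function on the other by
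\begin{equation}\label{defhor}
\hor\varphi(u)=\sum_{j\geq0}\frac{r^{j+1}}{r+1}\int1_{\Xi_j}(u+a)\,\varphi(a)\,da.
\end{equation}
Further variables of $\varphi$ are treated as parameters.

Let $\bV=\bV_K\oplus V'$ be an orthogonal decomposition in which $\bV_K$ is a hermitian $K$-line, and let $V_K$ be the other line. Fix an $F_0$-embedding $\iota:K\to\bC_p$. By \cite[\S2]{M2}, there is a principally polarized unitary module $X_\iota$ of signature $(1,[K:F_0]-1)$ over the integers of $\iota(K)\breve F$, with a self-adjoint action of $\cO_K$ which induces $\iota$ on $\cL$. Multiply its polarization by $\varpi^\kappa$, where $\kappa\in\{0,1\}$ is chosen such that $\Hom^0_{\cO_F}(\oY_\bF,X_{\iota,\bF})\cong\bV_K$. Then $\Hom_{\cO_F}(T(\oY),T(X_\iota))$ is the lattice $\Gamma_\kappa$ of $V_K$.

For any lattice $L'\subset V'$, the product $X_\iota\times(L'\otimes\oY)$ is now framed by $\bX_n$. Its rational Tate module is identified with $V_K\oplus V'$ by evaluation at $\mathbf t$. By Tate's theorem, the points of $\cN$ which are isogenous to it, compatibly with the framings, correspond bijectively to the self-dual lattices $\Lambda\subset V_K\oplus V'$. We denote them by $X_{\iota,\Lambda}$.

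\begin{thm}\label{thmcm}
At the point $X_{\iota,\Lambda}$, we have $\mu=e_K^{-1}\hor1_\Lambda$.
\end{thm}
\begin{proof}
\emph{An integral for $\tilde\mu$.} The construction of $H$ is functorial for $\cO_F$-linear isogenies. For $\oY$ it gives an \'etale group. For $X_\iota$ it gives a Lubin--Tate group $H_\iota$ for $K_F$, on which we may assume that $\varpi$ acts by $z\mapsto\iota(\varpi)z+z^{r^2}$. Let $\widetilde H_\iota=\varprojlim_\pi H_\iota(\cO_{\bC_p})$. For $y\in\widetilde H_\iota$, put
$$\nu(y)=\lim_{k\to\infty}r^{\kappa+2k}\,v_{H_\iota}\big((\varpi^{-k}y)_0\big).$$
If $y\neq0$, this sequence is eventually constant, with $0<\nu(y)<\infty$. The sets $\{\nu\geq b\}$ are $\cO_{K_F}$-modules, and $\nu(\varpi y)=r^2\nu(y)$. The lines $V_K$ and $\bV_K$ lie in $\widetilde H_\iota$, and they are distinct by \eqref{eqnonzero}. On their sum we can therefore write
$$\nu=\sum_\Xi c_\Xi1_\Xi,\qquad c_\Xi>0,\quad c_{\varpi\Xi}=r^2c_\Xi,$$
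where $\Xi$ runs through a chain of lattices which is stable under $\varpi^{\mathbb Z}$.

The group $H$ attached to $X_{\iota,\Lambda}$ has points $(\widetilde H_\iota\oplus V')/\Lambda$, and its identity component has points $\widetilde H_\iota/(\Lambda\cap V_K)$. The class of $(u,u')\in\bV$ lies in this component if and only if $(a,u')\in\Lambda$ for some $a\in V_K$. It is then the class of $u-a$. A coordinate on the quotient of a one-dimensional formal group by a finite subgroup is given by the product of the translates of a coordinate \cite{Lu}. We apply this to $(\Lambda\cap V_K)/\varpi^k\Gamma_\kappa$ for large $k$. As $\vol(\varpi^k\Gamma_\kappa)=r^{-\kappa-2k}$, we obtain
$$\tilde\mu(u,u')=\int_{V_K}1_\Lambda(a,u')\,\nu(u-a)\,da.$$
Equivalently,
\begin{equation}\label{eqtilde}
\tilde\mu=\sum_\Xi c_\Xi\vol(\Lambda\cap V_K\cap\Xi)\,1_{L(\Xi)},
\end{equation}
where $L(\Xi)$ consists of the $(u,u')$ such that $(a,u')\in\Lambda$ and $u-a\in\Xi$ for some $a\in V_K$.

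\emph{Determination of $\nu$.} The function $\nu$ does not depend on $V'$ or $\Lambda$, so we may choose these freely. Let $V'$ be $V_K$ with the opposite form. For large $s\equiv\kappa\bmod2$, take the self-dual lattice
$$\Lambda=\{(a,a')\in\Gamma_{-s}\times\Gamma_{-s}\mid a-a'\in\Gamma_s\}.$$
Identify $\bV$ with $\bV_K\oplus V_K$ by $(u,u')\mapsto u-u'$. For fixed $\Xi$ and large $s$, the corresponding term of \eqref{eqtilde} is $c_\Xi r^{-s}1_\Xi$.

Let $\Xi$ be the largest member of the chain with volume less than $1$. By Proposition \ref{propdisc}, $\Xi=L$ and the next larger member contains $\Xi^\vee$. So $\Xi\subset\Xi^\vee\subset\varpi^{-1}\Xi$. The $\cO_{K_F}$-length of $\Xi^\vee/\Xi$ is odd, hence equal to $1$. Every integral $\cO_{K_F}$-lattice of this anisotropic plane lies in $\Xi_0$, so $\Xi=\Xi_0$. By \eqref{eqtrunc}, $\mu$ takes the value $c_{\Xi_0}r^{-s}$.

The Galois group of $\iota(K)\breve F$ acts trivially on $V'$, and on $V_K$ through elements of $K_F$ of norm one. So the orbit of $\Lambda$ has at most $(r+1)r^{s-1}$ elements. Thus $X_{\iota,\Lambda}$ is defined over an extension of $\breve F$ of degree at most $e_K(r+1)r^{s-1}$. Every positive value of $\mu$ is at least the inverse of this number, whence
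\begin{equation}\label{eqlower}
c_{\Xi_j}\geq\frac{r^{j+1}}{e_K(r+1)}
\end{equation}
for $j=0$. This holds for both values of $\kappa$. Passing from $\kappa=0$ to $\kappa=1$ turns $\Xi_j$ into $\Xi_{j+1}$ and $\nu$ into $r\nu$. Together with periodicity, this shows that every $\Xi_j$ occurs in the chain and satisfies \eqref{eqlower}. The $\Xi_j$ form a maximal chain, so there are no other members.

For $\kappa=0$, a generator $y$ of $\Gamma_0$ gives a primitive $\varpi$-torsion point $(\varpi^{-1}y)_0$. Therefore
$$\sum_{j\leq0}c_{\Xi_j}=\nu(y)=\frac{r^2}{e_K(r^2-1)}=\sum_{j\leq0}\frac{r^{j+1}}{e_K(r+1)}.$$
So \eqref{eqlower} is an equality for all $j$.

\emph{Conclusion.} Return to arbitrary $V'$ and $\Lambda$. For $\Gamma_k\subset V_K$, let $\Lambda_k'=V'\cap(\Lambda+\Gamma_k)$. This is also the projection of $\Lambda\cap(\Gamma_k+V')$ to $V'$, so its dual is $\Lambda'_{-k}$. If $\Xi_j=\Gamma_k\oplus\Gamma_l$ with $\Gamma_k\subset V_K$, then $L(\Xi_j)=\Gamma_l\oplus\Lambda'_k$. Hence $L(\Xi_0)^\vee=L(\Xi_{-1})$. As $\bV$ is non-split, $\vol L(\Xi_j)<1$ exactly for $j\geq0$. The theorem follows from \eqref{eqtrunc} and \eqref{eqtilde}.
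\end{proof}

\section{The AFL for planar orders}
We now fix $R$ and let $u$ vary. We show that each side of \eqref{eqmain} is the sum of an explicit function and a Fourier eigenfunction. Until \S\ref{subsecind}, $R$ is assumed to be reduced.

\subsection{Choosing coordinates}
Write $E=R[1/p]=\prod_iK_i$. We consider all spaces $V=\bigoplus_iV_i$, where $V_i$ is a hermitian $K_i$-line. If $K_i$ is split, there is only one such line, and it has a self-dual lattice. We write $f_i=f_{K_i}$. Let $\hor_i$ be the operator \eqref{defhor} in the $i$-th variable if $K_i$ is inert, and zero otherwise.

Fix a character $\psi$ of $F_0$ with conductor $\cO$, and generators $\lambda_i$ of $\Hom_\cO(\cO_{K_i},\cO)$. Put $\tilde\lambda=\sum_i\lambda_i$ and define $\widetilde Q:V\to E$ by $h(au,u)=\tilde\lambda(a\widetilde Q(u))$. The group $SL_2(E)$ acts on distributions on $V$ by the Weil representation \cite[\S1]{JL}. The unipotent element $n(b)$ multiplies by $\psi(h(bu,u))$. The Weyl element acts by
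$$w\varphi(u)=\pm\int_V\varphi(u')\,\psi\big(\mathrm{tr}_{F/F_0}h(u,u')\big)\,du',$$
with the minus sign exactly when $V$ is non-split. We call a function \emph{$w$-invariant} if it is locally integrable and fixed by $w$ as a distribution.

Let $\Sigma\subset U(V)$ be generated by the elements $(\varpi_i,\varpi_i^{-1})\in K_{i,F}=K_i\times K_i$ for the split $K_i$. For a Schwartz function $\varphi$, the sum $\sum_{\gamma\in\Sigma}|\gamma\varphi|$ is locally integrable, by a geometric series. Modulo $\Sigma$, there are only finitely many $R_F$-lattices $L$ with $\pi L^\vee\subset L\subset L^\vee$. Indeed, each has bounded index in its span over the maximal order, and this span is at bounded distance from its dual. In particular,
$$\Lat=\sum_{\Lambda}1_\Lambda\qquad(\Lambda\subset V\text{ a self-dual $R_F$-lattice})$$
is $w$-invariant.

\subsection{Geometric Side}
Let $V=\bV$ be non-split and recall that $Y=\cZ(R)$.

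\begin{lem}\label{lemY}
The formal scheme $Y$ is the $\pi$-adic completion of a scheme, locally of finite type over $\bO$, with reduced generic fiber. Each irreducible component is a projective subvariety of $\cN_{\mathrm{red}}$ or is finite and flat over $\bO$.
\end{lem}
\begin{proof}
A map $\Spf\bF[[t]]\to Y$ gives a $p$-divisible group $X$ over $\bF[[t]]$. The idempotents of $E_F$ split its isocrystal. The rank of each summand equals the degree of a field acting on it, so each summand is isoclinic at both points of $\Spec\bF[[t]]$. Its total slope is constant. Hence $X$ is isoclinic, and so isogenous to a constant group \cite[Proposition 3.1]{OZ}. By rigidity, the framing extends over $\Spec\bF[[t]]$, and the map factors through $\cN_{\mathrm{red}}$. Thus $\pi$ generates an ideal of definition of $Y$.

Let $\Spf B\subset Y$ be open. Over $B[1/p]$, the bundle $\cD$ is free of rank one over the \'etale algebra $E\otimes B[1/p]$, so an $E$-stable hyperplane has no infinitesimal deformations. The affinoid algebra $B[1/p]$ is therefore unramified over $\breve F$, hence finite \'etale. So $B$ is finite over $\bO$ modulo its bounded $\pi$-power torsion, and in particular of finite type. The schemes $\Spec B$ glue along open immersions.
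\end{proof}

We denote this scheme again by $Y$, and use intersection theory over $\bO$ as in \cite[Chapter 20]{F}. Let $\mathbb P\to Y$ be the exceptional divisor of the blow-up of $\cM$ along $Y$, and let $\alpha$ be the first Chern class of its normal bundle. Put
$$\rho(t)=\sum_{k=0}^{n-1}c_{n-1-k}(\cV)(-t)^k.$$
By Lemma \ref{lemobs}, the normal bundle is a subbundle of $\cV$, so $c_n(\cV)=\alpha\rho(\alpha)$ on $\mathbb P$. For an irreducible component $W$ of $\mathbb P$ with multiplicity $m_W$, let $C_W$ be the pushforward of $m_W\rho(\alpha)\cap[W]$. It is a class of $1$-cycles on the image of $W$ in $Y$.

\begin{lem}\label{lemcycle}
We have $\Int(R,u)=\sum_WC_W\cdot\cZ(u)$, and only finitely many terms are non-zero.
\end{lem}
\begin{proof}
Finiteness holds because $Z$ is quasi-compact. Blow up $\cM$ in the product of the ideals of $Y$ and $Z$. The preimages $\widetilde Y,\widetilde Z,\widetilde D$ of $Y,Z,\cZ(u)$ are Cartier divisors, with Chern classes $\alpha,\beta,\gamma$. The first two are schemes of pure dimension $n$. The divisors $\widetilde Y-\widetilde Z$ and $D'=\widetilde D-\widetilde Z$ are effective and disjoint. The cycle $[\widetilde Y]$ pushes forward to $[\mathbb P]$, and likewise for $[\widetilde Z]$, as one checks on the spectra of affine opens of $\cM$. So $s(Z,\cM)$ is the pushforward of $(1+\beta)^{-1}\cap[\widetilde Z]$, and the sum in the lemma is the degree of $\rho(\alpha)\cap(\widetilde D\cdot[\widetilde Y])$.

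We have $\widetilde Z\cdot[\widetilde Y]=\alpha\cap[\widetilde Z]$ in $\mathrm{CH}_{n-1}(\widetilde Z)$. Indeed, this group is a graded piece of the rational Grothendieck group of coherent sheaves on $\widetilde Z$ \cite[\S18.3]{F}, and both sides are the class of $\cO_{\widetilde Y}\Lot\cO_{\widetilde Z}$. Near $D'$ the divisors $\widetilde Y$ and $\widetilde Z$ agree. So $D'\cdot[\widetilde Y]=D'\cdot[\widetilde Z]$, and $\alpha=\beta$ on this class. The sum is therefore the degree of
$$\big(\alpha\rho(\alpha)+(\gamma-\beta)\rho(\beta)\big)\cap[\widetilde Z]=\big(c_n(\cV)-\beta\rho(\beta)+\gamma\rho(\beta)\big)\cap[\widetilde Z].$$
The last bracket is the degree $n$ part of $c(\cV)(1+\gamma)(1+\beta)^{-1}$. On $Z$ we have $c(\cV)=c(\cT_\cN)$ and $1+\gamma=c(\cL)$, which gives $\Int(R,u)$.
\end{proof}

\begin{thm}[Li--Zhang]\label{thmlz}
For a projective curve $C\subset\cN_{\mathrm{red}}$, the function $u\mapsto C\cdot\cZ(u)$ extends to a $w$-invariant Schwartz function on $\bV$.
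\end{thm}
This is shown for Deligne--Lusztig curves in \cite[\S\S6.2--6.3]{LZ}. Every other curve lies in a Bruhat--Tits stratum, where it is homologous to a linear combination of these \cite[Theorem 5.3.2]{LZ}.

\begin{prop}\label{propgeo}
The function $\Int(R,\cdot)-\sum_if_i\hor_i\Lat$ on $\bV$ is $w$-invariant.
\end{prop}
\begin{proof}
Over each horizontal component $C$ of $Y$ there is exactly one dominant $W$. Its generic fiber is a reduced $\mathbb P^{n-1}$ by Lemma \ref{lemY}, so $C_W=[C]$. These $W$ together contribute the sum of the functions $\mu$ over all geometric points $X$ of the generic fiber of $Y$.

At such a point, $E$ acts on $\cL$ through an embedding $\iota$ of some $K_i$. If $K_i$ were split, an idempotent of $K_{i,F}$ would cut out an isogeny factor of $X$ of relative height $[K_i:F_0]$ and dimension $[K_i:F_0]/2+1$. This is impossible since $\bX_n$ is supersingular. So $K_i$ is inert. The Hodge filtration in $\bV\otimes_F\bC_p$ is determined by $\iota$, and points with the same Hodge filtration are isogenous compatibly with their framings \cite[Proposition 5.37]{RZ}. So the points belonging to $\iota$ are the $X_{\iota,\Lambda}$ with $\Lambda$ stable under $R$. There are $e_{K_i}f_i$ embeddings of $K_i$. By Theorem \ref{thmcm}, the horizontal contribution is $\sum_if_i\hor_i\Lat$.

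Each remaining $W$ contributes a $w$-invariant Schwartz function by Theorem \ref{thmlz}, compatibly with the action of $\Sigma$. Every $\bF$-point of $Y$ lies on $\cZ(L)$ for an $R_F$-lattice with $\pi L^\vee\subset L\subset L^\vee$, namely its lattice of homomorphisms. So the $W$ fall into finitely many $\Sigma$-orbits, and their sum converges in $L^1_{\mathrm{loc}}$.
\end{proof}

\subsection{Analytic Side}
We begin with one factor $K=K_i$, with normalized valuation $v_K$ and character $\psi_K=\psi\circ\lambda_i$. Put $\eta_K=(-1)^{f_Kv_K}$. Through $\widetilde Q$, a function on $K^\times$ is a function on the disjoint union of the hermitian $K$-lines. For a Schwartz function $\phi$ on $K^2$ and $t\in K^\times$, define
\begin{gather*}
\theta\phi(t)=\int_{K^\times}\phi(y,t/y)\,\eta_K(y)\,d^\times y,\qquad
\partial\phi(t)=\frac12\int_{K^\times}\phi(y,t/y)\,\eta_K(y)\,v_K(t/y^2)\,d^\times y,\\
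\hat\phi(y,z)=\int_{K^2}\phi(y',z')\,\psi_K(yz'+y'z)\,dy'dz'.
\end{gather*}
Here $\cO_K^\times$ and $\cO_K$ have volume $1$ for the respective measures. The functions $\theta\phi$ and $\partial\phi$ have at most logarithmic singularities, so they are locally integrable. The first identity below is the rank one case of the compatibility of transfer and Fourier transform \cite[Theorem 4.17]{Z2}.

\begin{lem}\label{lemrankone}
We have $w\theta\phi=\theta\hat\phi$ and $w(\partial-\hor\theta)\phi=(\partial-\hor\theta)\hat\phi$.
\end{lem}
\begin{proof}
If $K$ is split, the hermitian line is $K^2$ with $\widetilde Q(y,z)=yz$, and $\theta\phi$ is the average of $\phi$ over its unitary group. This gives the first identity in that case.

We may assume that $\phi=\phi_1\otimes\phi_2$, where each factor is of the form $1_{\varpi^a\cO_K}$ or $\chi1_{\varpi^a\cO_K^\times}$ with $\chi$ ramified and $\chi(\varpi)=1$. If the factors transform by different characters of $\cO_K^\times$, all terms vanish.

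\smallskip
\textbf{Case A:} $\phi=\chi1_{\varpi^a\cO_K^\times}\otimes\chi1_{\varpi^b\cO_K^\times}$.\\
Let $\chi$ have conductor $m$ and Gauss sum $g(\chi)=\sum_{y\in(\cO_K/\varpi^m)^\times}\chi(y)\psi_K(y/\varpi^m)$. Then
$$\hat\phi=r^{-a-b-2m}g(\chi)^2\cdot\chi^{-1}1_{\varpi^{-b-m}\cO_K^\times}\otimes\chi^{-1}1_{\varpi^{-a-m}\cO_K^\times}.$$
So $\partial=\frac{b-a}2\theta$ and $\hor\theta=0$ on both $\phi$ and $\hat\phi$. It remains to check the first identity for inert $K$. The function $\theta\phi=(-1)^a\chi1_{v_K=a+b}$ lives on the line of sign $(-1)^{a+b}$, and
$$w\theta\phi=(-1)^br^{-a-b-2m}\,g(\chi\circ N_{K_F/K})\,\chi^{-1}1_{v_K=-a-b-2m}.$$
This equals $\theta\hat\phi$ by the Hasse--Davenport relation $g(\chi\circ N_{K_F/K})=(-1)^mg(\chi)^2$, a case of the inductivity of local constants \cite[\S3.4]{T}.

\smallskip
\textbf{Case B:} $\phi=1_{\varpi^a\cO_K}\otimes1_{\varpi^b\cO_K}$.\\
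Put $m=a+b$, so that $\hat\phi=r^{-m}1_{\varpi^{-b}\cO_K}\otimes1_{\varpi^{-a}\cO_K}$. If $K$ is split, then again $\partial=\frac{b-a}2\theta$ on both functions, and we are done. Let $K$ be inert and write $\one_k=1_{\Gamma_k}$, so that $w\one_k=(-r)^{-k}\one_{-k}$. In all sums below, $k\not\equiv m\bmod2$. Summing over $v_K(y)$ gives
$$\theta\phi=(-1)^a\one_m,\qquad\partial\phi=\frac{b-a}2\,\theta\phi+(-1)^a\sum_{k>m}\one_k.$$
The first identity follows. The second becomes $wD_m=(-r)^{-m}D_{-m}$, where $D_m=\sum_{k>m}\one_k-\hor\one_m$.

By \eqref{defhor}, $\hor\one_m$ involves only the $\one_k$ with $k\geq0$. For $k\geq1$ the coefficient is
$$\frac{r^{k+1-\max(m,k+1)}+r^{k-\max(m,k-1)}}{r+1}=\min(1,r^{k-m}).$$
For odd $m$, the coefficient of $\one_0$ is $r^{1-\max(m,1)}/(r+1)$. Let $m\geq0$, and let $\varepsilon\in\{0,1\}$ be its parity. Then
$$D_m=-r^{-m}\Big(\sum_{0<k<m}r^k\one_k+\frac{\varepsilon r}{r+1}\one_0\Big),\qquad D_{-m}=\sum_{0<k<m}\one_{-k}+\frac{\varepsilon r}{r+1}\one_0.$$
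As $(-1)^{k+1}=(-1)^m$, we get $wD_m=(-r)^{-m}D_{-m}$. Applying $w$ once more settles negative $m$.
\end{proof}

We regard $\Orb$ and $\dOrb$ as functions on the spaces $V$ through $u\mapsto Q(u)$.

\begin{prop}\label{propan}
The function $\Orb$ is $w$-invariant on every $V$. If $V$ is non-split, then $\dOrb-\sum_if_i\hor_i\Orb$ is $w$-invariant on $V$.
\end{prop}
\begin{proof}
Take duals of lattices in $E$ with respect to $\tilde\lambda$. Write $\lambda=\tilde\lambda(c\,\cdot)$, so that $R^\vee=cR$ and $\widetilde Q=cQ$. Under $N=cI$, the ideals $QR\subset I\subset R$ correspond to the $R$-lattices with $1\in N^\vee$ and $\widetilde Q\in N$. The $R$-lattices in $E$ form finitely many $E^\times$-orbits, with compact open stabilizers. For $N=yN_0$, the condition reads $(y,\widetilde Q/y)\in N_0^\vee\times N_0$. Put $d(y)=\sum_if_iv_{K_i}(y_i)$. Up to additive constants depending only on $N_0$,
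$$\ell(R/I)=d(y),\qquad\ell(R/QR)-2\ell(R/I)=d(\widetilde Q/y^2).$$

Let $\theta$ be the tensor product of the operators $\theta$ for all $K_i$, and let $\partial_i$ be obtained by using $\partial$ in the $i$-th factor. There are then finite linear combinations $\phi_0,\phi_1$ of the functions $1_{N_0^\vee\times N_0}$ such that $\Orb=\theta\phi_0$ and
$$\frac12\sum_I(-1)^{\ell(R/I)}\big(\ell(R/QR)-2\ell(R/I)\big)=\theta\phi_1+\sum_if_i\partial_i\phi_0.$$
On a non-split space, the left hand side is $\dOrb$ because $\Orb$ vanishes. Each $1_{N_0^\vee\times N_0}$ is its own Fourier transform. Now apply Lemma \ref{lemrankone} in each variable.
\end{proof}

\subsection{The induction}\label{subsecind}
The next lemma is a variant of the argument in \cite{BP}.

\begin{lem}\label{lemunc}
Let $R\neq0$ be reduced and let $\xi$ be a non-zero-divisor in its Jacobson radical. A $w$-invariant function $\Phi$ on $V$ which vanishes outside $\{Q\in\xi R\}$ is zero almost everywhere.
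\end{lem}
\begin{proof}
The stabilizer of $\Phi$ in $SL_2(E)$ contains the $n(b)$ with $b\in\xi^{-1}R$ and their conjugates by $w$. So it meets $SL_2(K_1)$ in an open subgroup. This subgroup is normalized by the first component of $\left(\begin{smallmatrix}1&\xi^{-1}\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. That element has non-integral trace, so it contracts one unipotent subgroup and expands an opposite one. The open subgroup contains both, and hence equals $SL_2(K_1)$. Invariance under $n(K_1)$ forces $\Phi$ to be supported where the first component of $Q$ vanishes. This set has measure zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmplanar}]
Fix $A$, and choose $\xi\in A$ which is a regular parameter in each local factor. Then $A/(\xi)$ is a product of discrete valuation rings. Call $P\in A$ \emph{admissible} if it is prime to $\xi\pi$ and $A/(P)$ is reduced.

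Admissible elements are dense in $A$. To see this, we may assume that $A$ is local and $P$ is not a unit. By prime avoidance, a small perturbation makes $P$ prime to $\xi\pi$. Then $A$ is finite, flat and generically \'etale over $\cO[[P]]$. Its discriminant has finitely many zeros, so $P-\epsilon$ is admissible for all small $\epsilon\neq0$ in $\cO$. In particular, every ideal $\fa=(P,Q)$ of finite colength has such a presentation with $P$ admissible.

Given a presentation, put $R=A/(P)$ and equip $E_F$ with the form $\lambda(Qa\bar b)$ and the vector $u=1$. This space is non-split if and only if $\ell(A/\fa)$ is odd. Define
$$\Phi(\fa)=\begin{cases}\Orb(Q)-\Lat(u)&\text{if $\ell(A/\fa)$ is even,}\\ \dOrb(Q)-\Int(R,u)&\text{if $\ell(A/\fa)$ is odd.}\end{cases}$$
This depends only on $\fa$, by Proposition \ref{propinv} and because $\Lat(u)$ counts the Lagrangian submodules of $L^\vee/L$. By Proposition \ref{propinv} again, it suffices to show that $\Phi=0$.

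We treat all ideals of even colength first, and then those of odd colength. In each case we use induction on $\ell(A/(\xi,P))$, where $P$ is admissible. If this length is zero, then $\fa=A$ and $\Phi(\fa)=1-1=0$.

Fix $P$ and suppose that $Q\notin(\xi,P)$. In some local factor, $Q$ has smaller valuation than $P$ modulo $\xi$. Exchange $P$ and $Q$ in this factor, and perturb the new first generator to make it admissible. The induction hypothesis gives $\Phi((P,Q))=0$.

Now let $V$ be a space for $R=A/(P)$ of the parity under consideration. Consider on $V$ the function $\Orb-\Lat$, respectively $\dOrb-\Int(R,\cdot)$. We have just seen that it vanishes outside $\{Q\in\xi R\}$. In the even case it is $w$-invariant by Proposition \ref{propan}. In the odd case we already know that $\Orb=\Lat$, so it is $w$-invariant by Propositions \ref{propgeo} and \ref{propan}. By Lemma \ref{lemunc}, it vanishes almost everywhere. It is locally constant on $\{Q\in E^\times\}$, since the fractional ideal $QR$ is. So it vanishes on this whole set, which completes the induction.
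\end{proof}

By Proposition \ref{propred}, this also proves Theorem \ref{thmlie}.

\begin{rmk}
The right hand side of \eqref{eqmain} makes sense for every Gorenstein order, but in general it is not the intersection number of $\cZ(u)$ with a virtual cycle of $\cZ(R)$. Let
$$W=\{a\in\cO^6\mid a_1+a_2+a_3\equiv a_4+a_5+a_6\bmod\pi\},\qquad R=\cO+\pi W.$$
This order has embedding dimension five. It is Gorenstein, being self-dual for $\lambda(a)=\pi^{-2}(a_1+a_2+a_3-a_4-a_5-a_6)$. For even $m\geq2$, the elements $Q=\pi(\pi^{m-1},1,2,1,1,1)$ all come from one non-split space. Apart from $R$ and $QR$, the ideals containing $Q$ correspond to the $\cO$-submodules of
$$\pi W/Q(\cO+\pi\cO^6)\cong\cO/\pi^m\oplus\bF_q^3.$$
Counted by length, these have generating function $(1+t+\dots+t^{m-1})G(qt)+t^mG(t)$, where $G(t)=(1+t)(1+(q^2+q)t+t^2)$. This gives
$$\dOrb(Q)=m+3+q+q^2-\frac m2(q-1)(q^3-1),$$
which tends to $-\infty$ with $m$. On the other hand, $\cZ(R)$ is quasi-compact, since $\Sigma$ is trivial, and Lemma \ref{lemY} applies to it. By Theorem \ref{thmlz}, the function $C\cdot\cZ(u)$ is bounded below for every $1$-cycle $C$ on $\cZ(R)$ with effective horizontal part. We do not know what happens in embedding dimensions three and four.
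\end{rmk}

\end{document}
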